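\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Ku}{\operatorname{Ku}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}

\title{Stability conditions on non-commutative K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
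We determine the central charges of all numerical stability conditions on the Kuznetsov component of a cubic fourfold or of an even-dimensional Gushel--Mukai variety. Namely, the whole space of stability conditions, and not only its distinguished component, is a covering of Bridgeland's period domain.

We show that this covering factors through the maximal abelian one. If there are no $(-2)$-classes, it is connected and universal, which proves the strong form of Bridgeland's conjecture in this case.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\cA$ be the derived category of a complex projective K3 surface. Its numerical Grothendieck group $N,$ with the Mukai pairing $(v,v')=-\chi(v,v'),$ is an even lattice of signature $(2,m).$ The vectors $\delta\in N$ with $\delta^2=-2$ are called roots. Put
$$\sP=\{Z\in\Hom(N,\C)\mid \ker(Z:N_{\R}\to\C)\text{ is negative definite}\},$$
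$$\sP_0=\{Z\in\sP\mid Z(\delta)\ne 0\text{ for all roots }\delta\}.$$
The set $\sP$ has two connected components, distinguished by the orientation which $Z$ induces on positive definite planes. For a component $\sP^+$ we put $\sP_0^+=\sP^+\cap\sP_0.$ Let $\Stab(\cA)$ be the space of numerical stability conditions with the support property, and let $\pi:\Stab(\cA)\to\Hom(N,\C)$ be the central charge map.

\begin{theo}\label{th:Bridgeland}(\cite{Br2}) There are connected components $\Stab^{\dagger}(\cA)\subset\Stab(\cA)$ and $\sP^+\subset\sP$ such that $\pi$ restricts to a covering $\Stab^{\dagger}(\cA)\to\sP_0^+.$\end{theo}

The same holds when $\cA=\Ku(Y)$ is the Kuznetsov component of a smooth cubic fourfold $Y$ (\cite{BLMS}, \cite{BLMNPS}), or of a Gushel--Mukai variety $Y$ of dimension $4$ or $6$ (\cite{PPZ}). These are the main examples of K3 categories, see Definition \ref{defi:K3}. All these theorems concern one component, which is constructed explicitly. They leave open whether other components exist, and which central charges could occur there.

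Bridgeland conjectured for K3 surfaces that $\Stab^{\dagger}(\cA)$ is simply connected and preserved by all autoequivalences (\cite{Br2}, Conjecture 1.2). The strong form of this conjecture is the following.

\begin{conj}\label{conj:Bridgeland} Let $\cA$ be a K3 category with $\Stab(\cA)\ne\emptyset.$ Then $\pi$ identifies $\Stab(\cA)$ with the universal covering of $\sP_0^+.$\end{conj}

Bayer and Bridgeland \cite{BB} proved the original conjecture for K3 surfaces of Picard rank one. Huybrechts, Macr\`\i\ and Stellari \cite{HMS1} treated twisted K3 surfaces without spherical objects. An approach to contractibility via convexity is proposed in \cite{Con}. The closest result to ours is due to Ouchi \cite{Ou}: for any twisted K3 surface, autoequivalences act transitively on the components of $\Stab(\cA).$ In particular, in this case all components are coverings of $\sP_0^+.$

These results for surfaces do not apply to $\Ku(Y)$ in general. A surface has skyscraper sheaves, whose class is isotropic, while the lattice $N$ of $\Ku(Y)$ can be anisotropic. For example, for a very general cubic fourfold of discriminant $d\in 6\Z$ we have $N=A_2\oplus\langle -d/3\rangle.$ For $d=12$ this lattice is anisotropic and has roots; for $d=36$ it is anisotropic and has no roots.

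We can now state our main theorem.

\begin{theo}\label{th:main} Let $\cA$ be a K3 category with $\Stab(\cA)\ne\emptyset,$ for example the Kuznetsov component of any smooth cubic fourfold, or of any Gushel--Mukai fourfold or sixfold.

1) There is a component $\sP^+\subset\sP$ such that the image of $\pi$ equals $\sP_0^+,$ and $\pi:\Stab(\cA)\to\sP_0^+$ is a covering.

2) The map $\pi_*:H_1(\Stab(\cA),\Z)\to H_1(\sP_0^+,\Z)$ is zero. Equivalently, $\pi$ factors through the maximal abelian covering of $\sP_0^+.$

3) If $N$ has no roots, then Conjecture \ref{conj:Bridgeland} holds for $\cA.$ In particular, $\Stab(\cA)$ is contractible.\end{theo}

When $N$ has roots, we prove neither connectedness nor simple connectedness of $\Stab(\cA).$

Equivalences take stability conditions to stability conditions, so part 1) has a formal consequence.

\begin{cor}\label{cor:orientation} Any $\C$-linear exact equivalence between two categories as in Theorem \ref{th:main} takes $\sP^+$ to $\sP^+.$\end{cor}

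For K3 surfaces this is Szendr\H{o}i's orientation conjecture \cite{Sz}, proved in \cite{HMS2} and extended to twisted K3 surfaces in \cite{Re}. For cubic fourfolds it complements the derived Torelli theorem of Guo and Zhang \cite{GZ}, whose hypothesis is an orientation preserving Hodge isometry.

As in \cite{HMS2}, we deform the category so that almost all classes are obstructed. Our deformations are curved, and only a prescribed sublattice of rank one or two survives. Using the elementary modifications of Langton \cite{La} (see also \cite{AP}, \cite{BLMNPS}), we show that any rational stability condition gives Harder--Narasimhan filtrations on the generic fiber. This needs no moduli spaces, and no compatibility between the stability condition and the deformation. Hence one deformation serves for all components of $\Stab(\cA)$ at once. On the generic fiber we apply Mukai's lemma, in the manner of \cite{HMS1} and \cite{Hu}.

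The sections are arranged as follows.

Section \ref{sec:K3} contains the definition of K3 categories, and the facts on Hochschild homology and stability conditions which we use.

In Section \ref{sec:curved} we construct the deformations (Proposition \ref{prop:deformation}).

Section \ref{sec:Langton} deals with semistable reduction (Proposition \ref{prop:HN}).

In Section \ref{sec:main} we prove Theorem \ref{th:main}.

\section{K3 categories}
\label{sec:K3}

All DG categories are over $\C,$ and all modules are right modules. By an object of $\cA$ we mean an object of $\Perf(\cA).$ Complexes are cohomological, so $HH_n$ is the cohomology of the Hochschild complex in degree $-n.$ We call $X$ a Schur object if $\Ext^{<0}(X,X)=0$ and $\Hom(X,X)=\C.$

\begin{defi}\label{defi:K3} In this paper, a K3 category is a smooth and proper DG category $\cA$ with the following properties.

(K1) The Serre bimodule is isomorphic to $I_{\cA}[2],$ where $I_{\cA}$ is the diagonal bimodule. Further, $HH^0(\cA)=\C,$ and $HH_n(\cA)=0$ for odd $n.$

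(K2) The numerical Grothendieck group $N,$ with the form $-\chi,$ is an even lattice of signature $(2,m)$ for some $m\geq 0.$ The Chern character $K_0(\cA)\to HC_0^-(\cA)$ factors through $N.$

(K3) Each primitive $v\in N$ with $v^2\geq -2$ is the class of a Schur object.\end{defi}

\begin{prop} Let $Y$ be a smooth cubic fourfold, or a Gushel--Mukai variety of dimension $4$ or $6.$ Then $\Ku(Y)$ is a K3 category which has a stability condition.\end{prop}

\begin{proof} For (K1) see \cite{Ku}, \cite{KP}. The group $K_0^{top}(\Ku(Y))$ is an even lattice of signature $(4,20)$ with a Hodge structure of K3 type, and its sublattice $H$ of Hodge classes has signature $(2,m)$ (\cite{AT}, \cite{PPZ}). By \cite{BLMNPS}, Theorem 1.6 and \cite{PPZ}, Theorem 1.5, each primitive $v\in H$ with $v^2\geq -2$ is the class of an object which is stable for some numerical stability condition. Such vectors generate $H.$ Hence $N=H,$ and (K3) holds.

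The Chern character with values in $HP_0$ factors through $K_0^{top}$ (\cite{Bl}), hence through $N.$ Since odd Hochschild homology vanishes, the map $HC_0^-\to HP_0$ is injective. This gives (K2).\end{proof}

Fix a K3 category $\cA.$ A class $\xi\in HH^2(\cA)$ gives an element $\xi_X\in\Ext^2(X,X)$ for each object $X.$ The inclusion of Hochschild chains of length zero gives a map $\tr_X:\Ext^2(X,X)\to HH_{-2}(\cA).$ The class $ch(X)\in HH_0(\cA)$ is represented by the chain $\id_X,$ so
\begin{equation}\label{eq:trace}\tr_X(\xi_X)=\xi\cap ch(X).\end{equation}

\begin{lemma}\label{lem:HH} 1) We have $HH^3(\cA)=0$ and $\dim HH_{-2}(\cA)=1.$ The pairing $\cap:HH^2(\cA)\otimes HH_0(\cA)\to HH_{-2}(\cA)$ is perfect.

2) The map $ch:N\otimes\C\to HH_0(\cA)$ is injective.

3) If $X$ is a Schur object with non-zero class in $N,$ then $\tr_X$ is an isomorphism.\end{lemma}

\begin{proof} 1) By (K1), the inverse dualizing bimodule is $I_{\cA}[-2].$ Thus $HH_n(\cA)\cong HH^{2-n}(\cA),$ compatibly with the action of $HH^{\bullet}(\cA).$ It remains to apply Serre duality to the object $I_{\cA}$ of $\Perf(\cA\otimes\cA^{op}),$ where the Serre functor is $[4].$

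2) By the Riemann--Roch theorem \cite{Sh}, the form $\chi$ is the pullback of a bilinear form on $HH_0(\cA).$ It is non-degenerate on $N\otimes\C.$

3) Both spaces are one-dimensional, and $\tr_X\ne 0$ by \eqref{eq:trace}, 1) and 2).\end{proof}

For $\sigma=(Z,\cP)\in\Stab(\cA)$ we write $\phi_{\sigma}^{\pm}(X)$ for the largest and smallest phases of the semistable factors of $X\ne 0.$ Let $d(\sigma,\sigma')$ be the supremum of the numbers $|\phi^{\pm}_{\sigma}(X)-\phi^{\pm}_{\sigma'}(X)|.$ We call $\sigma$ rational if $Z(N)\subset\Q[i].$ We call $\phi\in\R$ a rational direction if $e^{i\pi\phi}\in\R_{>0}\cdot\Q[i].$

\begin{prop}\label{prop:stab} 1) The map $\pi$ is a local homeomorphism, and $d(\sigma,\sigma')\to 0$ when $\sigma'\to\sigma.$

2) If $\sigma$ and $\sigma'$ have the same central charge and $d(\sigma,\sigma')<1,$ then $\sigma=\sigma'.$

3) The map $\pi^{-1}(\sP_0)\to\sP_0$ is a covering, possibly empty over a component of $\sP_0.$

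4) If $\sigma$ is rational and $\phi$ is a rational direction, then the abelian category $\cP((\phi-1,\phi])$ is noetherian.\end{prop}

\begin{proof} For 1) and 2) see \cite{Br1}, Theorem 1.2 and Lemma 6.4. Part 3) is \cite{Br2}, Lemma 8.1 and Proposition 8.3. Their proofs use only the signature of $N$ and the inequality $v^2\geq -2$ for the classes of stable objects, which follows from Serre duality. Part 4) follows from \cite{AP}, Proposition 5.0.1, after multiplying $Z$ by an element of $\Q[i].$\end{proof}

We put $e(E)=\dim\Ext^1(E,E).$ In an iterated extension of $E^1,\dots,E^k,$ the object $E^1$ is the first subobject and $E^k$ is the last quotient. The next lemma goes back to Mukai \cite{Mu}.

\begin{lemma}\label{lem:Mukai} In the homotopy category of a pretriangulated DG category over a field, let $E$ be an iterated extension of $E^1,\dots,E^k.$ Suppose that $\Ext^0(E^i,E^j)=0=\Ext^2(E^j,E^i)$ for $i<j.$ Then $e(E)\geq\sum_je(E^j).$\end{lemma}

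\begin{proof} By induction we may assume $k=2.$ The endomorphism complex of $E$ then has a three-step filtration. In its spectral sequence, the only differentials which involve $\Ext^1(E^1,E^1)\oplus\Ext^1(E^2,E^2)$ come from $\Ext^0(E^1,E^2)$ or go to $\Ext^2(E^2,E^1).$\end{proof}

\section{Curved deformations}
\label{sec:curved}

Let $X_1,\dots,X_r$ be Schur objects with non-zero classes in $N.$ Denote by $\Lambda\subset N$ the saturation of the subgroup generated by these classes. Choose a generator $X_0$ of $\Perf(\cA),$ and a semi-free resolution of the full DG subcategory with objects $X_0,\dots,X_r.$ We regard it as a DG algebra $(B,d)$ over $S=\bigoplus_{i=0}^r\C e_i,$ where $e_i=\id_{X_i}.$ Then $\Perf(B)\simeq\Perf(\cA),$ and $X_i$ corresponds to $e_iB.$ Put $B^S=\bigoplus_ie_iBe_i.$

A curved deformation of $B$ is a pair of series
$$d_t=d+td_1+t^2d_2+\dots,\qquad w=tw_1+t^2w_2+\dots,$$
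where the $d_n$ are $S$-linear derivations of degree $1$ and $w_n\in B^S$ have degree $2,$ such that $d_t^2=[w,-]$ and $d_tw=0.$

Such pairs are the Maurer--Cartan elements of the DG Lie algebra $\operatorname{Der}_S(B)\oplus B^S[1].$ Since $B$ is semi-free, this is a quasi-isomorphic subalgebra of the shifted Hochschild cochain complex. Hence $(d_1,w_1)$ defines a class in $HH^2(\cA).$ Since $HH^3(\cA)=0,$ any deformation modulo $t^n$ extends to a deformation modulo $t^{n+1}.$ In such an extension we may add to $(d_n,w_n)$ any cocycle $(\theta,c),$ for example a coboundary $([a,-],da)$ with $a\in B^S$ of degree $1.$ We fix the sign of the identification with $HH^2(\cA)$ so that the class $\eta$ of $(\theta,c)$ satisfies $\eta_{X_i}=[e_ic].$

The following lemma is a form of the semiregularity theorem \cite{BF}. The idea to deduce semiregularity from Goodwillie's theorem is due to Pridham \cite{Pr}.

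\begin{lemma}\label{lem:semiregularity} Let $(d_t,w)$ be a deformation modulo $t^{n+1},$ where $n\geq 1.$ Suppose that $e_iw=t^ne_iw_n$ for $1\leq i\leq r.$ Then the elements $e_iw_n,$ $1\leq i\leq r,$ are closed, and the classes $o_i=\tr_{X_i}[e_iw_n]$ satisfy $\sum_im_io_i=0$ for each integral relation $\sum_im_i[X_i]=0$ in $N.$\end{lemma}

\begin{proof} The equality $d_tw=0$ gives $d(e_iw_n)=0.$

We use normalized Hochschild chains relative to $S.$ Consider the chains of the graded algebra $B[t],$ with tensor products over $S$ and not over $S[t].$ They are graded by weight, that is, by the total degree in $t.$ Let $\bar C$ be the quotient by the chains of weight $>n.$ It carries the Connes operator $\mathbf{B}$ and the curved Hochschild differential $b_t$ (\cite{GJ}). The latter is the sum of the terms given by multiplication, by $d_t,$ and by insertion of $w.$ The equations for $(d_t,w)$ hold modulo $t^{n+1},$ so $(\bar C,b_t,\mathbf{B})$ is a mixed complex. Denote by $C$ the mixed complex of $B,$ and let $u$ be a variable of degree $2.$

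The periodic complex $(\bar C((u)),b_t+u\mathbf{B})$ has a finite filtration by weight. Its subquotients are the periodic complexes of the weight components for the uncurved DG algebra $(B[t],d).$ The derivation $t\partial_t$ acts on the component of weight $j$ as multiplication by $j.$ This action is homotopic to zero by the Cartan homotopy formula \cite{Go}. So the components of positive weight are acyclic, and
\begin{equation}\label{eq:Goodwillie}\bar C((u))\to C((u))\quad\text{is a quasi-isomorphism.}\end{equation}

For $i\geq 1$ we have in $\bar C$
$$\mathbf{B}(e_i)=0,\qquad b_t(e_i)=\epsilon\, e_i\otimes e_iw=\epsilon\,\mathbf{B}(e_iw),\qquad b_t(e_iw)=0,$$
where $\epsilon$ is a universal sign. The last equality holds because $d(e_iw_n)=0$ and all other terms have weight $>n.$ Therefore
$$z=\sum_im_i(e_i-\epsilon u^{-1}e_iw)$$
is a cycle in $\bar C((u)).$ Its image in $C((u))$ represents the Chern character of $\sum_im_i[X_i],$ which vanishes by (K2). By \eqref{eq:Goodwillie}, $z$ is a boundary.

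For $0\leq j\leq n,$ let $C_j=C\otimes\C[t]/t^{j+1}$ be the $t$-linear mixed complex of the deformation, and put $L_j=C_j((u))/C_j[[u]].$ Collecting the powers of $t$ defines a map of mixed complexes $\bar C\to C_n.$ Applying it to $z,$ we see that $t^nu^{-1}\sum_im_ie_iw_n$ is a boundary in $L_n.$

By (K1), the complex $C$ has no odd cohomology. Each $L_j$ has an increasing exhaustive filtration whose subquotients are even shifts of $C,$ and so does $L_0/u^{-1}C.$ Hence these complexes have no odd cohomology either. It follows that both inclusions
$$u^{-1}C\longrightarrow L_0\stackrel{t^n}{\longrightarrow}L_n$$
are injective on even cohomology; the cokernel of the second one is $L_{n-1}.$ Thus $\sum_im_ie_iw_n$ is a boundary in $C.$\end{proof}

\begin{prop}\label{prop:deformation} There is a curved deformation of $B$ such that $e_iw=0$ for $1\leq i\leq r,$ and such that the class $\xi$ of $(d_1,w_1)$ satisfies
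$$\{v\in N\mid\xi\cap ch(v)=0\}=\Lambda.$$\end{prop}

\begin{proof} Let $U\subset HH^2(\cA)$ be the annihilator of $ch(\Lambda).$ By Lemma \ref{lem:HH}, each $v\in N\setminus\Lambda$ defines a non-zero functional on $U.$ Choose $\xi\in U$ on which none of these countably many functionals vanishes.

Let $(d_1,w_1)$ represent $\xi.$ By \eqref{eq:trace} and Lemma \ref{lem:HH}, 3), the elements $e_iw_1$ with $i\geq 1$ are exact. Subtracting a coboundary, we make them zero.

Let $n\geq 2,$ and suppose that the deformation is constructed modulo $t^n.$ Extend it arbitrarily modulo $t^{n+1}.$ By Lemma \ref{lem:semiregularity}, the assignment $[X_i]\mapsto o_i$ defines a linear map $\Lambda\otimes\C\to HH_{-2}(\cA).$ By Lemma \ref{lem:HH}, it has the form $v\mapsto\eta\cap ch(v)$ for some $\eta\in HH^2(\cA).$ Subtract from $(d_n,w_n)$ a cocycle which represents $\eta.$ Now the elements $e_iw_n$ with $i\geq 1$ have zero trace, so they are exact. Subtracting a coboundary, we make them zero. This completes the induction.\end{proof}

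Fix such a deformation, and put $R=\C[[t]],$ $K=\C((t)).$ By a family we mean a pair $E=(M,D),$ where $M$ is a graded $B$-module and $D=\sum_{n\geq 0}t^nD_n$ is an operator of degree $1$ on $M[[t]],$ such that
\begin{equation}\label{eq:family}D(xb)=D(x)b+(-1)^{|x|}x\,d_t(b),\qquad D^2(x)=-xw.\end{equation}
We also require that the reduction $E_0=(M,D_0)$ is a cofibrant DG module which is perfect in the derived category. The module $M$ need not be finitely generated. Since $e_iw=0,$ the pair $(e_iB,d_t)$ is a family with reduction $X_i$ for $1\leq i\leq r.$

Families form a pretriangulated $R$-linear DG category, with complexes of morphisms $\Hom_B(M,M')[[t]].$ Let $\cK$ be its homotopy category. Tensoring the morphisms with $K,$ we get a triangulated category $\cK_K,$ whose Ext groups we denote by $\Ext_K.$ Two families are called isogenous if they are isomorphic in $\cK_K.$

\begin{lemma}\label{lem:families} Let $E$ and $F$ be families.

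1) We have $\dim_K\Ext^j_K(E,F)\leq\dim_{\C}\Ext^j(E_0,F_0)$ for all $j,$ and the Euler characteristic of $\Ext^{\bullet}_K(E,F)$ equals $\chi(E_0,F_0).$ If $E_0$ is acyclic, then $E=0$ in $\cK.$

2) The class of $E_0$ lies in $\Lambda.$\end{lemma}

\begin{proof} 1) By the homological perturbation lemma, the complex of morphisms from $E$ to $F$ is homotopy equivalent to a complex with terms $\Ext^j(E_0,F_0)\otimes R.$

2) The existence of $D_1$ implies $\xi_{E_0}=0$ (cf. \cite{Lo}). Indeed, $\Ext^{\bullet}(E_0,E_0)$ is the Hochschild cohomology of $B$ with coefficients in $\Hom_{\C}(M,M),$ and $\xi_{E_0}$ is represented by the image of $(d_1,w_1).$ The coefficients of $t$ in \eqref{eq:family} say that this image is the coboundary of $\pm D_1.$ Now \eqref{eq:trace} gives $\xi\cap ch(E_0)=0.$\end{proof}

\section{Semistable reduction}
\label{sec:Langton}

We keep the deformation of the previous section, and take an arbitrary rational $\sigma=(Z,\cP)\in\Stab(\cA).$

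\begin{lemma}\label{lem:modification} Let $E$ be a family, and let $P\to E_0\to Q$ be a distinguished triangle in $\Perf(B).$ Then at least one of the following holds.

(a) There is a distinguished triangle $E'\to E\to E''$ in $\cK$ with $E'_0\cong P$ and $E''_0\cong Q.$

(b) The family $E$ is isogenous to a family whose reduction is the cone of a non-zero morphism $P[-1]\to Q.$\end{lemma}

\begin{proof} Represent the first arrow by a closed map $f:P\to E_0,$ with $P$ cofibrant. Since $P$ is projective as a graded module, its differential extends to an operator $\nabla$ on $P[[t]]$ which satisfies the Leibniz rule in \eqref{eq:family}. The operator $\kappa(x)=-\nabla^2(x)-xw$ is $B$-linear, commutes with $\nabla,$ and vanishes modulo $t.$ Hence the matrix
$$\begin{pmatrix}\nabla&1\\ \kappa&-\nabla\end{pmatrix}$$
defines a contractible family with reduction $\operatorname{Cone}(\id_P).$ Add it to $E.$ Then $P$ becomes a DG submodule of $E_0,$ split as a graded module, with quotient $Q=\operatorname{Cone}(f).$ So we may assume that
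$$M=P\oplus Q,\qquad D=\begin{pmatrix}D_P&\beta\\ \gamma&D_Q\end{pmatrix},$$
where $\beta$ and $\gamma$ are $B$-linear, and $\gamma\equiv 0\bmod t.$

Suppose that $\gamma\equiv t^n\gamma_n\bmod t^{n+1}$ for some $n\geq 1.$ By \eqref{eq:family} we have $\gamma D_P+D_Q\gamma=0,$ so $\gamma_n:P\to Q$ is a closed map of degree $1.$

If $\gamma_n$ is the differential of a map $h,$ we conjugate $D$ by $\left(\begin{smallmatrix}1&0\\ t^nh&1\end{smallmatrix}\right).$ This does not change $D$ modulo $t^n,$ and makes $\gamma$ divisible by $t^{n+1}.$ If this step can be made for all $n,$ then the product of the conjugating matrices converges, and in the limit $\gamma=0.$ This gives (a).

Otherwise, at some step $\gamma_n$ is not exact. The operator
$$\begin{pmatrix}D_P&t^n\beta\\ t^{-n}\gamma&D_Q\end{pmatrix}$$
is conjugate to $D$ after inverting $t.$ It defines a family whose reduction is the cone of $\gamma_n:P[-1]\to Q.$ This gives (b).\end{proof}

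\begin{lemma}\label{lem:cut} Let $E$ be a family with $E_0\in\cP(I)$ for an interval $I,$ and let $\phi$ be a rational direction. Then there is a distinguished triangle $E'\to\tilde E\to E''$ in $\cK$ such that $\tilde E$ is isogenous to $E,$ $[\tilde E_0]=[E_0],$ and
$$E'_0\in\cP(I\cap(\phi,\infty)),\qquad E''_0\in\cP(I\cap(-\infty,\phi]).$$\end{lemma}

\begin{proof} Apply Lemma \ref{lem:modification} to the triangle with $P\in\cP((\phi,\infty))$ and $Q\in\cP((-\infty,\phi]).$ In case (a) we are done. In case (b) we get a family $F$ isogenous to $E,$ with $F_0\in\cP(I)$ and $[F_0]=[E_0].$ We then repeat the procedure with $F.$

To see that it stops, consider the t-structure with heart $\cP((\phi-1,\phi]).$ The object $P[-1]$ lies in degrees $\leq 0,$ and $Q$ lies in degrees $\geq 0.$ So a non-zero morphism $P[-1]\to Q$ is non-zero on $H^0.$ Since $H^0(P)=0,$ we have an exact sequence
$$H^0(P[-1])\to H^0(Q)\to H^0(F_0)\to 0.$$
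Also $H^0(Q)=H^0(E_0).$ Thus $H^0(F_0)$ is the quotient of $H^0(E_0)$ by a non-zero subobject. The heart is noetherian by Proposition \ref{prop:stab}, 4), so case (b) can be applied only finitely many times.\end{proof}

\begin{prop}\label{prop:HN} Each family $E$ is isogenous to an iterated extension in $\cK$ of families $E^1,\dots,E^k,$ whose reductions are non-zero and $\sigma$-semistable of strictly decreasing phases. The classes $[E^j_0]$ are non-zero elements of $\Lambda$ with sum $[E_0].$\end{prop}

\begin{proof} In an extension of two families we may replace either of them by an isogenous family. After multiplying the connecting morphism by a power of $t,$ we get an extension in $\cK$ which is isogenous to the original one. So Lemma \ref{lem:cut} can be applied repeatedly. Cutting at finitely many points of $\frac12\Z,$ we reduce to the case $E_0\in\cP(I),$ where $I$ has length $\frac12.$

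After any further cuts, the semistable factors of the reductions of all pieces have phases in $I,$ and their central charges add up to $Z(E_0).$ These charges lie in a sector of angle $\pi/2,$ so each has absolute value at most $|Z(E_0)|.$ The group $Z(N)$ is discrete. Hence all these phases belong to a finite set which does not depend on the cuts.

Now cut at rational directions which separate the points of this set. Each piece then has semistable or zero reduction, and we omit the pieces of the second kind. The classes are non-zero because $Z(E^j_0)\ne 0.$ They lie in $\Lambda$ by Lemma \ref{lem:families}, 2).\end{proof}

By Lemma \ref{lem:families}, 1) and Serre duality in $\cA,$ these families satisfy
\begin{equation}\label{eq:orthogonality}\Ext_K^{\leq 0}(E^i,E^j)=0=\Ext_K^2(E^j,E^i)\quad\text{for }i<j.\end{equation}

\section{The space of stability conditions}
\label{sec:main}

We first choose the sublattice which will detect the orientation.

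\begin{lemma}\label{lem:lattice} There is a primitive positive definite sublattice $\Lambda=\Z x\oplus\Z y\subset N$ with $0\leq 2(x,y)\leq x^2\leq y^2.$ If $m\geq 1,$ we may assume $(x,y)>0.$\end{lemma}

\begin{proof} For $m=0$ take a reduced basis of $N.$ Let $m\geq 1.$

Consider a free abelian group of rank $\geq 2$ with a rational quadratic form, and a basis $p,q_2,q_3,\dots$ with $p^2>0.$ The vectors $(n+1)p+q_2$ and $np+q_j,$ $j\geq 2,$ also form a basis. So there are bases whose elements all have arbitrarily large positive square.

In particular, there is a primitive $x\in N$ with $x^2>|\operatorname{disc}N|.$ The subgroup $(x,N)\subset\Z$ contains $\operatorname{disc}N,$ so the homomorphism $(x,-):N/\Z x\to\Z/x^2\Z$ is non-zero. Equip $N/\Z x$ with the form given by orthogonal projection to $x^{\perp};$ its signature is $(1,m).$ Choose a basis of $N/\Z x$ whose elements have square $>x^2.$ One of these elements has non-zero image in $\Z/x^2\Z.$ Up to sign, it has a lift $y\in N$ with $0<2(x,y)\leq x^2.$ The pair $x,y$ has the required properties.\end{proof}

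For such $\Lambda,$ put $c=(x,y)$ and
$$(v_1,\dots,v_r)=\begin{cases}(x,\ y,\ y-x)&\text{if }c>0,\\ (x,\ x+y,\ y,\ y-x)&\text{if }c=0,\end{cases}\qquad v_{r+1}=-x.$$
These vectors are primitive, and $(v_j,v_{j+1})>0$ for $1\leq j\leq r.$ They make a half-turn in the direction given by the basis $x,y.$

\begin{lemma}\label{lem:indecomposable} Suppose that $v_j=z_1+\dots+z_k,$ where $k\geq 2$ and $z_l\in\Lambda\setminus\{0\}.$ Then $\sum_lz_l^2\geq v_j^2,$ and the inequality is strict if $c>0.$\end{lemma}

\begin{proof} We have
$$(ax+by)^2=(x^2-c)a^2+(y^2-c)b^2+c(a+b)^2.$$
Each of the integral linear forms $a,$ $b,$ $a+b$ which occurs here with a positive coefficient has absolute value at most $1$ on $v_j.$ For such a form $\lambda$ we get $\sum_l\lambda(z_l)^2\geq|\lambda(v_j)|=\lambda(v_j)^2.$ This proves the inequality.

Let $c>0.$ Then all three coefficients are positive. The sum of the squares of the three forms equals $2$ on $v_j,$ and is at least $2$ on each $z_l.$ So one of the three inequalities is strict.\end{proof}

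\begin{proof}[Proof of Theorem \ref{th:main}] Part 1) is proved in Steps 1 and 2, part 2) in Step 3, and part 3) in Step 4.

\medskip
\noindent{\it Step 1.} We show that $\pi(\Stab(\cA))\subset\sP_0.$

Let $v\in N$ be primitive with $v^2\geq -2.$ We claim that $Z(v)\ne 0$ for each $\sigma=(Z,\cP).$ Rational central charges are dense in the hyperplane $\{Z(v)=0\},$ and $\pi$ is open. So we may assume that $\sigma$ is rational.

Apply Section \ref{sec:curved} to a single Schur object of class $v,$ which exists by (K3). Then $\Lambda=\Z v,$ and we get a family $E$ with $[E_0]=v.$ In Proposition \ref{prop:HN} we have $k\geq 1,$ because $v\ne 0.$ The object $E^1_0$ is non-zero and semistable, and its class is a multiple of $v.$ This proves the claim. In particular, $Z(\delta)\ne 0$ for all roots $\delta.$

Suppose that $Z$ vanishes on a non-zero $p\in N_{\R}$ with $p^2\geq 0.$ Then $p$ is a limit of rational vectors of positive square. Hence there are homomorphisms arbitrarily close to $Z$ which vanish on a vector of $N$ of positive square. This contradicts the claim, since $\pi$ is open. So $\ker Z$ is negative definite.

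\medskip
\noindent{\it Step 2.} We show that all central charges lie in the same component of $\sP.$

Take $\Lambda$ and $v_1,\dots,v_{r+1}$ as above. By Step 1, for each $\sigma$ the map $Z:\Lambda_{\R}\to\C$ is an isomorphism. Let $\varepsilon(\sigma)=\pm 1$ be the orientation of the basis $Z(x),Z(y).$ We have to prove that $\varepsilon$ is constant. It is locally constant, so it suffices to consider rational $\sigma.$

First let $m\geq 1,$ so that $c>0.$ Apply Section \ref{sec:curved} to Schur objects $X_1,\dots,X_r$ of classes $v_1,\dots,v_r.$ Let $F_j$ be a family with reduction $X_j,$ and put $F_{r+1}=F_1[1].$ The Euler characteristic of $\Ext^{\bullet}_K(F_j,F_{j+1})$ is $-(v_j,v_{j+1})<0,$ so this graded space is non-zero in some odd degree. Shifting $F_2,\dots,F_{r+1}$ successively by even integers, we arrange that
\begin{equation}\label{eq:cycle}\Ext^1_K(F_j,F_{j+1})\ne 0\quad(1\leq j\leq r),\qquad F_{r+1}=F_1[s],\end{equation}
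where $s$ is odd. So far no stability condition has been used. We will show that $\varepsilon(\sigma)=s$ for each rational $\sigma.$

Apply Proposition \ref{prop:HN} to $F_j,$ and put $z_l=[E^l_0]\in\Lambda\setminus\{0\}.$ By Lemma \ref{lem:families}, the space $\Ext_K^{\bullet}(E^l,E^l)$ lies in degrees $0,1,2,$ and its Euler characteristic is $-z_l^2\ne 0.$ Hence $E^l\ne 0$ in $\cK_K,$ and there $e(E^l)\geq z_l^2+1.$ By \eqref{eq:orthogonality} and Lemma \ref{lem:Mukai},
\begin{equation}\label{eq:count}\sum_{l=1}^k(z_l^2+1)\leq e(F_j)\leq e(X_j)=v_j^2+2.\end{equation}
Lemma \ref{lem:indecomposable} now gives $k=1.$

Thus $F_j$ is isogenous to a family whose reduction $G_j$ is $\sigma$-semistable of class $v_j.$ We take $G_{r+1}=G_1[s],$ and denote by $\phi_j$ the phase of $G_j.$ By \eqref{eq:cycle} and Lemma \ref{lem:families} we have $\Ext^1(G_j,G_{j+1})\ne 0.$ By Serre duality also $\Ext^1(G_{j+1},G_j)\ne 0.$ Therefore
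$$|\phi_{j+1}-\phi_j|\leq 1.$$
On the other hand, the ray through $Z(v_{j+1})$ is obtained from the ray through $Z(v_j)$ by rotation through an angle $\varepsilon(\sigma)\pi\alpha_j,$ where $0<\alpha_j<1$ and $\sum_j\alpha_j=1.$ Hence $\phi_{j+1}-\phi_j=\varepsilon(\sigma)\alpha_j,$ and
$$s=\phi_{r+1}-\phi_1=\varepsilon(\sigma).$$

If $m=0,$ then $\Lambda=N$ and no deformation is needed. We run the same argument in $\Perf(\cA)$ instead of $\cK_K,$ with the usual Harder--Narasimhan filtrations. By Serre duality, the terms $z_l^2+1$ in \eqref{eq:count} can be replaced by $z_l^2+2.$ So $k=1$ even when $c=0.$ In this case the objects $X_j$ themselves are semistable for every $\sigma,$ rational or not.

We have shown that $\pi(\Stab(\cA))\subset\sP_0^+$ for one component $\sP^+.$ The space $\sP_0^+$ is connected, being the complement in $\sP^+$ of a locally finite union of complex hyperplanes. Now 1) follows from Proposition \ref{prop:stab}, 3).

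\medskip
\noindent{\it Step 3.} We prove 2).

Let $v$ be a root, or a primitive vector of positive square. Take the deformation with $\Lambda=\Z v$ and the family $E$ from Step 1. Since $v^2\ne 0,$ any family whose reduction has non-zero class is non-zero in $\cK_K.$ For $\sigma\in\Stab(\cA)$ put
$$\psi(\sigma)=\inf\{\phi^+_{\sigma}(F_0)\mid F\text{ is isogenous to }E\}.$$
For such $F$ we have $\Hom(E_0,F_0)\ne 0$ by Lemma \ref{lem:families}, so $\psi(\sigma)\geq\phi^-_{\sigma}(E_0)>-\infty.$ Moreover, $|\psi(\sigma)-\psi(\sigma')|\leq d(\sigma,\sigma').$ Hence $\psi$ is continuous.

Let $\sigma$ be rational, and take $E^1,\dots,E^k$ from Proposition \ref{prop:HN}. If $\phi$ is the phase of $E^1_0,$ then $\psi(\sigma)\leq\phi.$ The morphism $E^1\to E$ in $\cK_K$ is non-zero by \eqref{eq:orthogonality}. So $\Hom(E^1_0,F_0)\ne 0$ for each $F$ isogenous to $E,$ and therefore $\psi(\sigma)=\phi.$ The class of $E_0^1$ is a non-zero multiple of $v,$ which gives
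$$Z(v)\in\R\cdot e^{i\pi\psi(\sigma)}.$$
By continuity this holds for all $\sigma.$ Thus the function $Z(v)$ has winding number zero along every loop in $\Stab(\cA).$

It remains to check that these winding numbers detect $H_1(\sP_0^+,\Z).$ The space $\sP^+$ is a principal $GL_2^+(\R)$-bundle over the contractible space of positive definite planes. So $\pi_1(\sP^+)=\Z$ is generated by the loop $\rho$ which rotates a central charge. For each root $\delta,$ the divisor $\{Z(\delta)=0\}\subset\sP^+$ is the analogous space for the lattice $\delta^{\perp},$ so it is connected. Hence $H_1(\sP_0^+,\Z)$ is generated by $\rho$ and by meridians $\mu_{\delta},$ one for each pair $\pm\delta.$ Along a class $a\rho+\sum a_{\delta}\mu_{\delta},$ the winding number of $Z(v)$ with $v^2>0$ is $a,$ and that of $Z(\delta)$ is $a+a_{\delta}.$ If they all vanish, the class is zero.

\medskip
\noindent{\it Step 4.} We prove 3).

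Now $\sP_0^+=\sP^+$ is homotopy equivalent to a circle. By 1) and 2), each component of $\Stab(\cA)$ is its universal covering. It remains to prove connectedness.

Choose $Z\in\sP^+$ such that $Z(f)/Z(f')\notin\R$ for all non-proportional $f,f'\in N.$ Acting by $GL_2^+(\R),$ we may also assume that $Z$ restricts to an isometry $(\ker Z)^{\perp}\to\C.$ Let $\sigma$ and $\sigma'$ have central charge $Z.$ Even shifts preserve each component of $\Stab(\cA).$ So it suffices to show that $\sigma=\sigma'$ after an even shift of $\sigma'.$ We first prove that, after such a shift, there is a constant $b<1$ with the following property.

\smallskip
$(*)$ Let $A\ne 0$ be semistable of phase $\phi$ for $\sigma$ or for $\sigma'.$ Then there is an object $F$ with $\chi(F,A)>0$ which is semistable for both $\sigma$ and $\sigma',$ with the same phase, lying in $(\phi-b,\phi-\frac12).$
\smallskip

Let $m=0.$ By Step 2, the objects $X_j$ are semistable for $\sigma$ and $\sigma',$ and the differences of their phases are determined by $Z.$ After an even shift the phases agree. Since $(v_j,v_{j+1})>0,$ all $\alpha_j$ are less than $\frac12.$ Choose $b<1$ with $b-\frac12>\max_j\alpha_j.$ Then some shift $F$ of some $X_j$ has phase in $(\phi-b,\phi-\frac12).$ The angle between $Z(F)$ and $Z(A)$ is obtuse, so $\chi(F,A)>0.$

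Let $m\geq 1.$ Denote by $\nu$ the smallest non-negative value of $v^2$ on $N\setminus\{0\},$ and by $\Sigma$ the set of primitive vectors of square $\nu.$ Consider any stability condition. As there are no roots, the classes of stable objects have non-negative squares. Non-isomorphic stable objects of the same phase have non-negative Mukai pairing. So each non-zero semistable object $A$ satisfies $[A]^2\geq\nu,$ and $e(A)\geq\nu+2.$ By Lemma \ref{lem:Mukai}, each Schur object with class in $\Sigma$ is therefore semistable.

The group $O(N)$ is a lattice in $O(2,m).$ By Borel density, its invariant subset $\Sigma$ is infinite. Hence the lines through vectors of $\Sigma$ accumulate at a non-empty closed invariant set of real isotropic lines. Each orbit of a lattice on a real flag variety is dense (\cite{Mo}, Lemma 8.5). Since $\Sigma=-\Sigma,$ we conclude that $\Sigma$ meets every open cone in $N_{\R}$ which contains a non-zero isotropic vector.

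For a Schur object $F$ with class in $\Sigma,$ put $n(F)=\phi_{\sigma}(F)-\phi_{\sigma'}(F)\in 2\Z.$ Suppose that the classes of two such objects $F,F'$ are neither orthogonal nor proportional. Then $\Ext^l(F,F')\ne 0$ for some $l.$ For both stability conditions the number $\phi(F')+l-\phi(F)$ lies in $(0,2),$ so $n(F)=n(F').$ By the previous paragraph, for any two vectors of $\Sigma$ there is a third one which is neither orthogonal nor proportional to either of them. Hence $n$ is constant, and after an even shift it is zero.

Take $b=\frac34,$ and let $A$ be as in $(*).$ Choose $f_+\in(\ker Z)^{\perp}$ with $Z(f_+)=e^{i\pi(\phi-5/8)}.$ Then $(f_+,[A])<0.$ Choose $f_-\in\ker Z$ with $f_-^2=-1$ and $(f_-,[A])\leq 0.$ The isotropic vector $f_++f_-$ lies in the open cone
$$\{f\mid (f,[A])<0,\ Z(f)\in\R_{>0}\,e^{i\pi\theta}\text{ for some }\theta\in(\phi-b,\phi-\tfrac12)\}.$$
So this cone meets $\Sigma,$ and (K3) gives the required $F$ up to an even shift. This proves $(*).$

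Now let $X$ be $\sigma$-semistable of phase $\theta.$ Let $A\to X\to X'$ be the triangle in which $A$ is the $\sigma'$-semistable factor of largest phase $\phi.$ Take $F$ from $(*).$ By comparison of phases and Serre duality, $\Ext^l(F,A)=0$ for even $l\ne 0.$ Hence $\Hom(F,A)\ne 0.$ Further, $\Hom(F,X'[-1])=0,$ since all $\sigma'$-phases of $X'[-1]$ are less than $\phi-1.$ So $\Hom(F,X)\ne 0,$ and $\phi^+_{\sigma'}(X)<\theta+b.$

The same estimate holds with $\sigma$ and $\sigma'$ interchanged. Apply it to the $\sigma'$-semistable factor $A'$ of $X$ of smallest phase. Since $\Hom(X,A')\ne 0,$ we get
$$\theta\leq\phi^+_{\sigma}(A')<\phi^-_{\sigma'}(X)+b.$$
These two bounds for all $\sigma$-semistable $X$ give $d(\sigma,\sigma')\leq b<1$ (\cite{Br1}, Lemma 6.1). By Proposition \ref{prop:stab}, 2), we have $\sigma=\sigma'.$\end{proof}

\begin{thebibliography}{BLMNPS}

\bibitem[AP]{AP} D.~Abramovich, A.~Polishchuk, Sheaves of $t$-structures and valuative criteria for stable complexes, J. Reine Angew. Math. 590 (2006).

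\bibitem[AT]{AT} N.~Addington, R.~Thomas, Hodge theory and derived categories of cubic fourfolds, Duke Math. J. 163 (2014).

\bibitem[BB]{BB} A.~Bayer, T.~Bridgeland, Derived automorphism groups of K3 surfaces of Picard rank 1, Duke Math. J. 166 (2017).

\bibitem[BLMNPS]{BLMNPS} A.~Bayer, M.~Lahoz, E.~Macr\`\i, H.~Nuer, A.~Perry, P.~Stellari, Stability conditions in families, Publ. Math. IH\'ES 133 (2021).

\bibitem[BLMS]{BLMS} A.~Bayer, M.~Lahoz, E.~Macr\`\i, P.~Stellari, Stability conditions on Kuznetsov components, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).

\bibitem[Bl]{Bl} A.~Blanc, Topological K-theory of complex noncommutative spaces, Compos. Math. 152 (2016).

\bibitem[Br1]{Br1} T.~Bridgeland, Stability conditions on triangulated categories, Ann. of Math. 166 (2007).

\bibitem[Br2]{Br2} T.~Bridgeland, Stability conditions on K3 surfaces, Duke Math. J. 141 (2008).

\bibitem[BF]{BF} R.-O.~Buchweitz, H.~Flenner, A semiregularity map for modules and applications to deformations, Compos. Math. 137 (2003).

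\bibitem[Con]{Con} Contractibility of stability spaces of K3 categories I: A convexity criterion, arXiv:2612.42107.

\bibitem[GJ]{GJ} E.~Getzler, J.~D.~S.~Jones, $A_{\infty}$-algebras and the cyclic bar complex, Illinois J. Math. 34 (1990).

\bibitem[Go]{Go} T.~Goodwillie, Cyclic homology, derivations, and the free loopspace, Topology 24 (1985).

\bibitem[GZ]{GZ} H.~Guo, R.~Zhang, Derived Torelli for Kuznetsov components of cubic fourfolds, arXiv:2611.01716.

\bibitem[Hu]{Hu} D.~Huybrechts, The K3 category of a cubic fourfold, Compos. Math. 153 (2017).

\bibitem[HMS1]{HMS1} D.~Huybrechts, E.~Macr\`\i, P.~Stellari, Stability conditions for generic K3 categories, Compos. Math.
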